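\documentclass{amsart}
\usepackage{amssymb}
\usepackage{tikz-cd}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fbar}{\overline{\mathbb{F}}}
\newcommand{\HH}{\mathrm{HH}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dlog}{dlog}

\title{Traces of differential forms along finite flat maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hochschild homology has traces along all finite locally free homomorphisms, and these traces compose. The corresponding problem for K\"ahler differential forms goes back to Lipman's work on residues, and the existence of such traces is posed as a question in the Stacks project. We show that over a nonzero base ring, traces of $q$-forms always exist if and only if $q!$ is invertible, and that they can be chosen compatibly with base change and composition if and only if $q \leq 1$. Thus there is no transitive theory even in characteristic zero. We deduce that Milnor $K$-theory of local rings and motivic cohomology of singular schemes do not have finite flat transfers, and that the bound $(n-1)!$ of Nesterenko and Suslin for the kernel of $K^M_n \to K_n$ is sharp.
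\end{abstract}

\maketitle

\section{Introduction}

Traces carry information the wrong way along a finite map. If a commutative ring $B$ is finitely generated and projective over a subring $A$, then an element of $B$ has a trace in $A$, a unit has a norm, and a class in algebraic $K$-theory or Hochschild homology has a transfer. These constructions work however singular the rings are, and they compose correctly in towers. For Hochschild homology there is a formal reason. The transfer $\chi_{B/A}$ is the Euler characteristic of the dualizable bimodule $B$, in the sense of Ponto's bicategorical trace \cite{Ponto}, and Euler characteristics respect composition \cite[Proposition 7.5]{PS}.

The trace formula for Grothendieck's residue symbol \cite[III.9]{Hartshorne} calls for one more construction of this kind, a trace of differential forms. Lipman \cite{Lipman} approached it by proving an adjointness between traces and cotraces in Hochschild (co)homology and then passing to forms through the antisymmetrization map $\theta$. Barhite \cite{Barhite} identified the bicategorical structure behind the adjointness, and recovered its degree zero case from a general theorem on shadows and coshadows. The passage to forms is a separate matter. One would like a map $\tau$ on the left of the following square which is as well behaved as the map on the right:
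\begin{equation}
\label{eq:square}
\begin{tikzcd}
	\Omega^q_B \arrow[r, "\theta"] \arrow[d, dashed, "\tau"'] & \HH_q(B) \arrow[d, "\chi_{B/A}"] \\
	\Omega^q_A \arrow[r, "\theta"'] & \HH_q(A)
\end{tikzcd}
\end{equation}
We will not require the square to commute. By a \emph{trace} we mean any $\Omega_A$-linear map $\Omega_B \to \Omega_A$ which is the usual trace in degree zero.

Two constructions are known. When $A \to B$ is a local complete intersection, Garel \cite{Garel} and Kunz \cite[\S 16]{Kunz} define traces in all degrees, compatible with base change and composition; see also \cite[Tag 0FLC]{Stacks}. For arbitrary $A \to B$, Ang\'eniol \cite{Angeniol} and Lipman \cite[\S 4.6]{Lipman} define a trace of $q$-forms by a formula which involves division by $q!$; this approach is developed further by H\"ubl \cite{Hubl}. Lipman left open the conditions under which a trace of forms exists, and the Stacks project asks for a proof or a counterexample to existence for all finite locally free morphisms, in its section on trace maps on de Rham complexes \cite{Stacks}. Our main theorem determines exactly how far a general theory can go (the terms are made precise in Definitions~\ref{defn:trace} and \ref{defn:system}).

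\begin{thm}
\label{thm:main}
Let $k$ be a nonzero commutative ring and let $q \geq 0$.
\begin{enumerate}
\item Every finite locally free homomorphism of $k$-algebras has a trace on forms of degree at most $q$ if and only if $q!$ is invertible in $k$.
\item Such traces can be chosen to be transitive and compatible with base change if and only if $q \leq 1$.
\end{enumerate}
\end{thm}

The ``if'' statements come from the construction of Ang\'eniol and Lipman. To our knowledge, both converses are new. Neither assumes that traces commute with $d$ or have anything to do with Hochschild homology.

The counterexample in (1) is a flat abelian cover of a normal affine toric variety, with integral total space and with degree prime to the characteristic. For $2$-forms in characteristic $2$ it has degree $25$. The same cover over $\Z$ shows that $q!$ is precisely the denominator needed for traces of $q$-forms. In the proof, this number appears as the number of simplices in the standard triangulation of a $q$-cube. After a base change we obtain a nonzero form which is killed by a finite flat cover of degree prime to the characteristic, so no reasonable weakening of the definition of trace can avoid the obstruction.

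The obstruction in (2) is of a different kind and is present over $\Q$. It comes from the fact that the Pauli matrices anticommute while their tensor squares commute. Symmetry forces a certain trace built from the matrices to vanish, and transitivity would then force the trace built from their tensor squares to vanish as well. But the latter can be computed by deforming to a smooth base, and it is not zero.

Differential forms describe the infinitesimal part of Milnor $K$-theory, so these obstructions also apply to norm maps. Norms on Milnor $K$-theory exist for finite field extensions and for finite \'etale extensions of semilocal rings with infinite residue fields \cite{Kerz09}. They do not extend to finite flat maps.

\begin{thm}
\label{thm:milnor_intro}
\leavevmode
\begin{enumerate}
\item For every prime $p$ and every $n > p$, there is a finite free extension $R \to S$ of Artinian local $\Fbar_p$-algebras, of rank prime to $p$, such that $K^M_n(R) \to K^M_n(S)$ kills an element of order $p$.
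\item Over an infinite field of characteristic other than $2$, the usual norm on units does not extend to norms on $K^M_2$ and $K^M_3$ for finite free extensions of local algebras which satisfy the projection formula, base change, and transitivity.
\item For $n \geq 1$, the least positive integer which annihilates the kernel of $K^M_n(R) \to K_n(R)$ for every local ring $R$ with infinite residue field is $(n-1)!$.
\end{enumerate}
\end{thm}

That $(n-1)!$ annihilates the kernel in (3) is a theorem of Nesterenko and Suslin \cite{NS}; we prove that it cannot be improved. In particular $K^M_3(R) \to K_3(R)$ need not be injective, although it is injective for fields \cite[\S VI.4]{Weibel}. Parts (1) and (2) show that the motivic cohomology of Elmanto and Morrow \cite{EM} has no finite flat transfers (Corollary~\ref{cor:motivic}). This contrasts both with algebraic $K$-theory and with $\mathbb{A}^1$-invariant motivic homotopy theory, where such transfers play a central role \cite{HJNTY}.

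Section~\ref{sec:hochschild} fixes the definitions and reviews the trace of Ang\'eniol and Lipman. The two parts of Theorem~\ref{thm:main} are proven in Sections~\ref{sec:existence} and \ref{sec:transitivity}, and Theorem~\ref{thm:milnor_intro} is proven in Section~\ref{sec:milnor}.

\section{Hochschild homology and trace}
\label{sec:hochschild}

In this section we say what a trace of differential forms should be and recall how Hochschild homology supplies one up to a factorial. Rings other than matrix rings are commutative. We work over a base ring $k$, and $\Omega_A = \bigoplus_j \Omega^j_A$ denotes the algebra of K\"ahler forms of $A$ relative to $k$. We often omit $\wedge$ between forms, and we use the same symbol for a form and its image under a ring homomorphism.

\subsection{Traces of differential forms}

An \emph{extension} is a homomorphism $A \to B$ of $k$-algebras which makes $B$ a finitely generated projective $A$-module. It is \emph{free} if this module is free.

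\begin{defn}
\label{defn:trace}
A \textbf{trace in degrees $\leq q$} for an extension $A \to B$ is a collection of additive maps $\tau : \Omega^j_B \to \Omega^j_A$, for $0 \leq j \leq q$, such that $\tau = \Tr_{B/A}$ for $j = 0$ and
\[
	\tau(\alpha \beta) = \alpha\, \tau(\beta)
\]
whenever $\alpha \in \Omega_A$ and $\beta \in \Omega_B$ are homogeneous of total degree at most $q$.
\end{defn}

\begin{defn}
\label{defn:system}
A \textbf{system of traces} in degrees $\leq q$ is a choice of trace $\tau_{B/A}$ for every extension, compatible with base change: for every homomorphism $A \to A'$, every identification $B' \cong B \otimes_A A'$ of $A'$-algebras, and every $\beta \in \Omega^{\leq q}_B$, the image of $\tau_{B/A}(\beta)$ in $\Omega_{A'}$ is $\tau_{B'/A'}(\beta)$. The system is \textbf{transitive} if $\tau_{C/A} = \tau_{B/A} \circ \tau_{C/B}$ for all extensions $A \to B \to C$.

A \textbf{system of traces on local rings} is defined in the same way, except that $A$, $B$, $A'$, $B'$, and $C$ are required to be local. The homomorphism $A \to A'$ need not be local.
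\end{defn}

In particular, the traces in a system are equivariant for automorphisms of an extension, including those which act nontrivially on $A$.

\begin{example}
\label{ex:generic}
Suppose that $A$ is a domain with fraction field $K$ and that $L = B \otimes_A K$ is \'etale over $K$. Then $\Omega_L = L \otimes_K \Omega_K$, and $\Tr_{L/K} \otimes 1$ gives a map $\Tr : \Omega_B \to \Omega_K$, the \emph{generic trace}. Every $\beta \in \Omega_B$ satisfies $f\beta = \sum b_i \alpha_i$ for some nonzero $f \in A$, some $b_i \in B$, and some $\alpha_i \in \Omega_A$. Hence if $\tau$ is a trace, the image of $\tau(\beta)$ in $\Omega_K$ is $\Tr(\beta)$. Call an element of $\Omega_K$ \textbf{integral} if it is in the image of $\Omega_A$. A trace in degrees $\leq q$ can exist only if generic traces of $q$-forms are integral.
\end{example}

\subsection{The Hochschild trace}

Given an extension $A \to B$, write $B$ as a direct summand of $A^n$. Multiplication then defines a possibly nonunital homomorphism $\mu : B \to M_n(A)$, and
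\[
	b_0 \otimes \cdots \otimes b_j \longmapsto \sum_{i_0, \ldots, i_j} \mu(b_0)_{i_0 i_1} \otimes \mu(b_1)_{i_1 i_2} \otimes \cdots \otimes \mu(b_j)_{i_j i_0}
\]
is a map of Hochschild complexes. The induced map $\chi_{B/A} : \HH_j(B) \to \HH_j(A)$ is independent of the choice of summand (see \cite[\S 4.5]{Lipman} and \cite[\S 1.2]{Loday}). The formula shows that it is transitive and compatible with base change.

There are natural maps \cite[\S 1.3]{Loday}
\begin{align*}
	\theta &: \Omega^j_A \to \HH_j(A), & a_0\, da_1 \cdots da_j &\mapsto \sum_{\sigma \in S_j} \sgn(\sigma)\, a_0 \otimes a_{\sigma(1)} \otimes \cdots \otimes a_{\sigma(j)}, \\
	\pi &: \HH_j(A) \to \Omega^j_A, & a_0 \otimes \cdots \otimes a_j &\mapsto a_0\, da_1 \cdots da_j.
\end{align*}
They satisfy $\pi\theta = j!$, and they are inverse isomorphisms for $j \leq 1$. Define $T_j = \pi \circ \chi_{B/A} \circ \theta : \Omega^j_B \to \Omega^j_A$. Explicitly,
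\begin{equation}
\label{eq:T}
	T_j(b_0\, db_1 \cdots db_j) = \sum_{\sigma \in S_j} \sgn(\sigma) \tr\bigl(\mu(b_0)\, d\mu(b_{\sigma(1)}) \cdots d\mu(b_{\sigma(j)})\bigr).
\end{equation}

\begin{prop}[{\cite{Angeniol}, \cite[\S 4.6]{Lipman}}]
\label{prop:AL}
For $\alpha \in \Omega^i_A$ and $\beta \in \Omega^j_B$,
\begin{equation}
\label{eq:projection}
	T_{i+j}(\alpha\beta) = \frac{(i+j)!}{j!}\, \alpha\, T_j(\beta).
\end{equation}
If $q!$ is invertible in $k$, then the maps $T_j/j!$ form a system of traces in degrees $\leq q$. This system is transitive if $q \leq 1$.
\end{prop}

\begin{proof}
The maps $T_j$ commute with base change, so to prove (\ref{eq:projection}) we may localize $A$ and compute $\mu$ using a basis of $B$. For $a \in A$, the matrices $\mu(a)$ and $d\mu(a)$ are then $a$ and $da$ times the identity. Thus $T_j$ is $A$-linear. In the formula (\ref{eq:T}) for $T_{j+1}(da\, \beta)$, the factor $da$ occupies each of $j+1$ positions, and moving it to the front gives $T_{j+1}(da\, \beta) = (j+1)\, da\, T_j(\beta)$. This implies (\ref{eq:projection}), and the second statement follows because $T_0 = \Tr_{B/A}$. For $j \leq 1$, the isomorphism $\theta$ identifies $T_j$ with $\chi_{B/A}$, which is transitive.
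\end{proof}

Equation (\ref{eq:projection}) has two consequences which hold over any base ring.

\begin{cor}
\label{cor:upper}
In the situation of Example~\ref{ex:generic}, $q! \Tr(\beta)$ is integral for every $\beta \in \Omega^q_B$. If $A \to B$ is any free extension of rank $n$, then the kernel of $\Omega^q_A \to \Omega^q_B$ is annihilated by $q!\, n$.
\end{cor}

\begin{proof}
For $b \in B$ and $\alpha \in \Omega^q_A$ we have $T_q(b\alpha) = q! \Tr_{B/A}(b)\, \alpha$. As in Example~\ref{ex:generic}, it follows that $T_q(\beta)$ maps to $q!\Tr(\beta)$ in $\Omega^q_K$. For the second statement take $b = 1$.
\end{proof}

\section{Existence of traces}
\label{sec:existence}

We now show that the factorial in Corollary~\ref{cor:upper} cannot be reduced. Throughout this section $k$ is a domain, $q \geq 2$, and $\ell \geq 5$ is an integer which is nonzero in $k$.

\subsection{A toric cover}

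Let $G = (\Z/\ell)^q$, with standard basis $g_1, \ldots, g_q$, and put $g_0 = -(g_1 + \cdots + g_q)$. No nonempty proper subset of $\{g_0, \ldots, g_q\}$ has sum zero.

Let $\Lambda$ be the free abelian group on symbols $e_v$ for $v \in G \setminus \{0\}$, and set $e_0 = 0$. Let $\Lambda_0$ be the kernel of the map $\Lambda \to G$ sending $e_v$ to $v$. It is generated by the elements
\[
	[v, w] := e_v + e_w - e_{v+w}.
\]
For $u \in \Lambda$, write $|u|$ for the sum of its coordinates and $u^-$ for the sum of the absolute values of its negative coordinates. Define
\[
	P = \{ u \in \Lambda_0 : u^- \leq |u| \}.
\]
The inequality says that $|u|$ plus the sum of any set of coordinates of $u$ is nonnegative. So $P$ is the set of points of $\Lambda_0$ in a rational polyhedral cone, and it is a finitely generated saturated monoid. It contains every $[v, w]$.

\begin{lem}
\label{lem:degree_one}
Every nonzero $u \in P$ has $|u| \geq 1$. If $|u| = 1$, then $u = [v, w]$ with $v$, $w$, and $v + w$ all nonzero.
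\end{lem}

\begin{proof}
If $|u| = 0$, then $u^- = 0$ and so $u = 0$. If $|u| = 1$, then $u$ has the form $e_v$ or $e_v + e_w - e_z$, with $v, w, z$ nonzero. Since $u \in \Lambda_0$, the first case is impossible, and in the second $z = v + w$.
\end{proof}

Write $y^u$ for the monomial in $k[\Lambda]$ corresponding to $u \in \Lambda$, and define
\[
	A = k[P], \qquad B = \bigoplus_{v \in G} A\, y^{e_v} \subset k[\Lambda].
\]
The sum is direct because the $e_v$ lie in distinct cosets of $\Lambda_0$, and it is a subring because $y^{e_v} y^{e_w} = y^{[v,w]} y^{e_{v+w}}$. Thus $B$ is a domain which is free of rank $\ell^q$ over $A$. When $k$ is a field, $A$ is the coordinate ring of a normal affine toric variety. The extension of fraction fields $K \subset L$ is separable, since $(y^{e_v})^\ell \in A$. In particular $\Omega_K \subset \Omega_L$.

\begin{rmk}
This cover is a base change of a known one. Building on work of Pardini, Tonini \cite{Tonini} uses the monoid generated by the $[v,w]$ to describe the main component of the stack of ramified abelian covers. We have enlarged his monoid to make it saturated.
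\end{rmk}

Put $x_a = y^{e_{g_a}}$ for $0 \leq a \leq q$, and let $m = e_{g_0} + \cdots + e_{g_q} \in P$. We will study the form
\[
	\omega = x_0\, dx_1 \cdots dx_q \in \Omega^q_B.
\]
If $f = \prod_{a=1}^q \ell x_a^\ell \in A$ and $\eta = y^m\, d(x_1^\ell) \cdots d(x_q^\ell) \in \Omega^q_A$, then
\begin{equation}
\label{eq:f_omega}
	f\omega = \eta \quad \text{in } \Omega^q_B.
\end{equation}
So the image of $\omega$ in $\Omega^q_L$ is the element $\omega_K := \eta/f$ of $\Omega^q_K$, and $\Tr(\omega) = \ell^q \omega_K$.

\subsection{Denominators}

\begin{thm}
\label{thm:denominator}
For $c \in k$, the form $c\, \omega_K$ is integral if and only if $c \in q!\, \ell^q k$.
\end{thm}

\begin{proof}
The form $q!\, \ell^q \omega_K$ is integral by Corollary~\ref{cor:upper}. Conversely, suppose that $c\, \omega_K$ is integral.

\smallskip\noindent\emph{Step 1: a relation in an exterior power.}
The form $c\, dx_0 \cdots dx_q$ is integral, since it is $d(c\, \omega_K)$. Identify $u \in \Lambda$ with $\dlog y^u$, so that $\Omega_{k[\Lambda]} = k[\Lambda] \otimes_\Z \bigwedge \Lambda \subset \Omega_L$. The image of $\Omega^{q+1}_A$ is spanned over $k$ by the forms
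\[
	y^{u + u_0 + \cdots + u_q}\, u_0 \wedge \cdots \wedge u_q, \qquad u \in P, \quad u_0, \ldots, u_q \in P \setminus \{0\}.
\]
We compare coefficients of $y^m$. Since $|m| = q + 1$, only terms with $u = 0$ and all $|u_i| = 1$ contribute. Call an expression $m = u_0 + \cdots + u_q$, with $u_i \in P$ and $|u_i| = 1$, a \emph{decomposition}. We find that $c\, e_{g_0} \wedge \cdots \wedge e_{g_q}$ is a $k$-linear combination of the elements $u_0 \wedge \cdots \wedge u_q$ given by decompositions. We are free to reorder each decomposition, as this only changes a sign.

We can replace $e_{g_0}$ and $u_0$ by $m$ without changing these exterior products. Since $m$ is part of a basis of $\Lambda$, it follows that
\begin{equation}
\label{eq:relation}
	c\, e_{g_1} \wedge \cdots \wedge e_{g_q} = \sum_{\gamma} c_\gamma\, u_1 \wedge \cdots \wedge u_q \quad \text{in } k \otimes_\Z {\textstyle\bigwedge^q} (\Lambda/\Z m)
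\end{equation}
for some $c_\gamma \in k$, where $\gamma = (u_0, \ldots, u_q)$ runs over the decompositions, each taken in one order of our choosing.

\smallskip\noindent\emph{Step 2: the decompositions.}
By Lemma~\ref{lem:degree_one}, a decomposition has $u_i = [v_i, v_i']$ with $v_i$, $v_i'$, and $v_i + v_i'$ nonzero. The equation $\sum u_i = m$ says that the list of all $2q+2$ entries $v_i, v_i'$ is a rearrangement of the list consisting of $g_0, \ldots, g_q$ and the $q+1$ sums $v_i + v_i'$. Choose such a rearrangement, so that $q+1$ of the entries are matched with $g_0, \ldots, g_q$.

If both entries of some $u_i$ are matched in this way, then after reordering we have $u_1 = [g_a, g_b]$ with $a \neq b$. We call such a decomposition \emph{degenerate}.

Otherwise each $u_i$ has exactly one such entry. After reordering, $u_a = [g_a, v_a]$ for every $a$, and there is a permutation $\nu$ of $\{0, \ldots, q\}$ with $v_{\nu(a)} = v_a + g_a$. The sum of the $g_a$ over any cycle of $\nu$ is zero, so $\nu$ is a single cycle. Put $w = v_{\nu(0)}$ and $\sigma(j) = \nu^j(0)$ for $1 \leq j \leq q$. Then $\sigma \in S_q$, and
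\[
	u_{\sigma(j)} = [g_{\sigma(j)}, w_{j-1}], \qquad \text{where} \qquad w_j := w + g_{\sigma(1)} + \cdots + g_{\sigma(j)}.
\]
We call $w_0, \ldots, w_q$ the \emph{vertices} of $(w, \sigma)$. For this decomposition, $u_1 \wedge \cdots \wedge u_q$ equals
\[
	U_{w, \sigma} := \sgn(\sigma) \bigwedge_{j=1}^q \bigl(e_{g_{\sigma(j)}} + e_{w_{j-1}} - e_{w_j}\bigr).
\]
Thus the right side of (\ref{eq:relation}) is a sum $\sum_{w \in G,\, \sigma \in S_q} c_{w,\sigma} U_{w,\sigma}$ plus degenerate terms, where $c_{w,\sigma} = 0$ if $(w, \sigma)$ does not arise. We now apply two linear maps to (\ref{eq:relation}), each of which kills the degenerate terms.

\smallskip\noindent\emph{Step 3: only one cube contributes to $c$.}
Define $\phi : \Lambda \to \Z^q$ by sending $e_v$ to the representative of $v$ with coordinates in $\{3 - \ell, \ldots, 2\}$. This range contains $-1$, $0$, and $1$, so $\phi$ kills $m$ and every $[g_a, g_b]$ with $a \neq b$. It sends $e_{g_1}, \ldots, e_{g_q}$ to the standard basis.

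For $a \geq 1$, we have $\phi([g_a, v]) = \ell\, \phi(e_{g_a})$ if the $a$th coordinate of $v$ is $2$, and $\phi([g_a, v]) = 0$ otherwise. The elements $w_{j-1}$ and $w$ have the same $\sigma(j)$th coordinate. Hence $U_{w,\sigma}$ maps to $\ell^q$ times the standard generator of $\bigwedge^q \Z^q$ if $w$ is the point $z := (2, \ldots, 2)$, and to zero otherwise. So (\ref{eq:relation}) gives
\begin{equation}
\label{eq:count}
	c = \ell^q \sum_{\sigma \in S_q} c_{z, \sigma}.
\end{equation}

\smallskip\noindent\emph{Step 4: the coefficients in that cube are equal.}
Let $Q = \{2, 3\}^q \subset G$, and let $\psi : \Lambda \to \Z^Q$ be the projection onto the coordinates indexed by $Q$. Because $\ell \geq 5$, the residues $2$ and $3$ differ from $-1$, $0$, and $1$. So $\psi$ kills each $e_{g_a}$, and also $m$ and each $[g_a, g_b]$ with $a \neq b$. Expanding the product which defines $U_{w,\sigma}$, we see that (\ref{eq:relation}) becomes
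\begin{equation}
\label{eq:cycle}
	\sum_{w, \sigma} c_{w,\sigma} \sgn(\sigma) \sum_{i=0}^q (-1)^i \bigwedge_{j \neq i} \psi(e_{w_j}) = 0.
\end{equation}

Fix $\sigma$ and $0 < i < q$, and let $z_0, \ldots, z_q \in Q$ be the vertices of $(z, \sigma)$. We extract the coefficient of $\bigwedge_{j \neq i} \psi(e_{z_j})$ in (\ref{eq:cycle}). Suppose the vertices of a pair $(w, \sigma')$ include all $z_j$ with $j \neq i$. We have $z_q - z_0 = (1, \ldots, 1)$, and the only difference of two vertices of $(w, \sigma')$ with this value is $w_q - w_0$. Hence $w = z$. Counting nonzero coordinates of $z_j - z$ shows that $w_j = z_j$ for $j \neq i$. Therefore $\sigma'$ is $\sigma$ or $\sigma \circ (i \;\, i{+}1)$. These permutations have opposite signs, so (\ref{eq:cycle}) gives
\[
	c_{z, \sigma} = c_{z,\, \sigma \circ (i \; i+1)}.
\]
Adjacent transpositions generate $S_q$, so $c_{z,\sigma}$ is independent of $\sigma$. Now (\ref{eq:count}) says that $c = q!\, \ell^q c_{z, \mathrm{id}}$.
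\end{proof}

\begin{rmk}
The pairs $(z, \sigma)$ index the $q!$ simplices in Freudenthal's triangulation of the cube with vertex set $Q$. Step 4 says that $\sum_\sigma c_{z,\sigma} (z, \sigma)$ is a cycle relative to the boundary of the cube, so it is a multiple of the fundamental class. Step 3 counts its simplices.
\end{rmk}

\begin{cor}
\label{cor:no_trace}
If $q!$ is not invertible in $k$, then $A \to B$ has no trace in degrees $\leq q$. If $k = \Z$, then $\Tr(\omega)$ has order exactly $q!$ modulo integral forms.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:denominator}, $c \Tr(\omega) = c\, \ell^q \omega_K$ is integral if and only if $c \in q!\, k$. The first statement follows from Example~\ref{ex:generic}.
\end{proof}

This proves Theorem~\ref{thm:main}(1). Indeed, one direction is Proposition~\ref{prop:AL}. If $q!$ is not invertible in the base ring, choose a maximal ideal containing it and apply Corollary~\ref{cor:no_trace} over the residue field, with $\ell$ prime to its characteristic. Forms of algebras over the residue field are the same relative to either base.

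\begin{example}
For $k = \mathbb{F}_2$, $q = 2$, and $\ell = 5$, we obtain a finite flat, generically \'etale morphism of degree $25$ between affine varieties which has no trace on $2$-forms. In particular it has no trace map on de Rham complexes, which answers the question in \cite{Stacks}. We do not know the smallest possible degree of such an example.
\end{example}

\subsection{Forms killed by a flat cover}

A trace for a free extension of invertible rank splits the pullback of forms. The next result shows that this pullback need not even be injective.

\begin{thm}
\label{thm:kernel}
Let $p \leq q$ be a prime not dividing $\ell$, and let $k$ be either a field of characteristic $p$ or a discrete valuation ring of mixed characteristic $(0, p)$. There is a free extension $R \to S$ of rank $\ell^q$ between Artinian local $k$-algebras with the same residue field as $k$, and a form $\alpha \in \Omega^q_R$ which maps to zero in $\Omega^q_S$ and whose annihilator in $k$ is $q!\, k$.
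\end{thm}

\begin{proof}
Let $A' = A[t]/(ft)$ and $\alpha = t\eta \in \Omega^q_{A'}$. By (\ref{eq:f_omega}), $\alpha$ maps to $tf\omega = 0$ in the forms of $B \otimes_A A'$.

Suppose that $c\alpha = 0$ for some $c \in k$. The algebra $\Omega_{A'}$ is the quotient of $\Omega_{A[t]}$ by the ideal generated by $ft$ and $d(ft)$. Taking components of degree one in $t$, where $dt$ has degree one, we get
\[
	c\, t\eta = ft\beta + (t\, df + f\, dt)\, \beta'
\]
for some $\beta \in \Omega^q_A$ and $\beta' \in \Omega^{q-1}_A$. The coefficient of $dt$ shows that $f\beta' = 0$, so $\beta'$ vanishes in $\Omega_K$. Then $c\eta = f\beta$ in $\Omega_K$. This means that $c\, \omega_K$ is integral, so $c \in q!\, k$ by Theorem~\ref{thm:denominator}.

It remains to pass to an Artinian quotient. Take $c = 1$ if $k$ is a field, and otherwise let $c$ be $q!$ divided by a uniformizer. Then $c\alpha \neq 0$, and every ideal of $k$ not containing $c$ lies in $q!\, k$. Grade $A'$ by $\deg y^u = |u|$ and $\deg t = 1$. Its degree zero part is $k$; let $\mathfrak{n}$ be its homogeneous maximal ideal. The graded pieces of $\Omega^q_{A'}$ are finite $k$-modules, so $\bigcap_N \mathfrak{n}^N \Omega^q_{A'} = 0$. Choose $N$ with $c\alpha \notin \mathfrak{n}^N \Omega^q_{A'}$, and put
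\[
	R = A'/\mathfrak{n}^{N+1}, \qquad S = B \otimes_A R.
\]
The kernel of $\Omega^q_{A'} \to \Omega^q_R$ lies in $\mathfrak{n}^N \Omega^q_{A'}$, so $c\alpha \neq 0$ in $\Omega^q_R$. Hence the annihilator of $\alpha \in \Omega^q_R$ lies in $q!\, k$. It contains $q!$ by Corollary~\ref{cor:upper}, as $\ell$ is a unit. Finally, $S$ is generated over $R$ by the nilpotent elements $y^{e_v}$ with $v \neq 0$, so it is local with the same residue field.
\end{proof}

\section{Transitivity of traces}
\label{sec:transitivity}

Over a field of characteristic zero, Proposition~\ref{prop:AL} gives a system of traces in all degrees. In this section we show that neither it nor any other system is transitive.

\begin{thm}
\label{thm:transitivity}
Let $k$ be a field of characteristic other than $2$. There is no transitive system of traces on local rings in degrees $\leq 2$.
\end{thm}

Fix such a field, and fix a system of traces $\tau$ on local rings in degrees $\leq 2$. We will compute $\tau$ on a few extensions using only linearity and base change, and then find that these values contradict transitivity. Unadorned tensor products are over $k$. We write $R \ltimes N$ for the ring $R \oplus N$ in which the $R$-module $N$ is an ideal of square zero.

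\subsection{Degeneration}

The first lemma allows us to replace an algebra by an associated graded algebra. It uses a Rees construction similar to those in \cite{Poonen} and \cite[Section 2]{HJNTY}.

\begin{lem}
\label{lem:rees}
Let $A \to C$ be a free extension of finite-dimensional local $k$-algebras with residue field $k$. Let $C_0 \subset C$ be an $A$-subalgebra, and let
\[
	C_0 = F_0 \subset F_1 \subset \cdots \subset F_r = C
\]
be $C_0$-submodules such that $C_0$ and each $F_j/F_{j-1}$ are free over $A$. Put $N = \bigoplus_{j=1}^r F_j/F_{j-1}$. Then for every $\beta \in \Omega^2_{C_0}$,
\[
	\tau_{C/A}(\beta) = \tau_{(C_0 \ltimes N)/A}(\beta).
\]
\end{lem}

\begin{proof}
Consider
\[
	\mathcal{C} = C_0[t] + \sum_{j=1}^r t^{r+j} F_j[t] \subset C[t].
\]
The product of any two of the last $r$ summands lies in $t^{2r+2} C[t] \subset t\mathcal{C}$, so $\mathcal{C}$ is a subring. It is free over $A[t]$; a basis consists of a basis of $C_0$ together with $t^{r+j}$ times a lift of a basis of $F_j/F_{j-1}$, for each $j$. As $C_0$-algebras, $\mathcal{C}/t\mathcal{C} \cong C_0 \ltimes N$ and $\mathcal{C}[t^{-1}] = C[t^{\pm 1}]$.

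Let $A_1 = A \otimes k[t]_{(t)}$, $A_2 = A \otimes k(t)$, and $C_i = \mathcal{C} \otimes_{A[t]} A_i$ for $i = 1, 2$. All four rings are local, and $C_2 = C \otimes_A A_2$. By base change, $\tau_{C_1/A_1}(\beta)$ and $\tau_{C/A}(\beta)$ have the same image in $\Omega_{A_2}$. The map
\[
	\Omega_{A_1} = \Omega_A \otimes \Omega_{k[t]_{(t)}} \longrightarrow \Omega_A \otimes \Omega_{k(t)} = \Omega_{A_2}
\]
is injective, so they agree in $\Omega_{A_1}$. Now set $t = 0$.
\end{proof}

\subsection{Two computations}

Let
\[
	E = k[X_1, X_2, X_3]/(X_1^3, X_2^3, X_3^3), \qquad \omega = X_1\, dX_2\, dX_3 \in \Omega^2_E.
\]
If $R$ is a finite-dimensional local $k$-algebra and $Y_1, Y_2, Y_3 \in M_n(R)$ are commuting matrices with $Y_i^3 = 0$, define a local ring
\[
	E_R(Y_1, Y_2, Y_3) = (E \otimes R) \ltimes R^n,
\]
where $X_i$ acts on $R^n$ by $Y_i$. It is a free extension of $R$. Write $\tau(Y_1, Y_2, Y_3) \in \Omega^2_R$ for the trace of $\omega$ in this extension.

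We first take $R$ to be
\[
	D = k[x_1, x_2, x_3]/(x_1, x_2, x_3)^2.
\]
In $\Omega_D$ we have $x_i\, dx_i = 0$ and $x_i\, dx_j = -x_j\, dx_i$. So $\Omega^2_D$ is spanned over $k$ by the forms $dx_i\, dx_j$ and $x_1\, dx_2\, dx_3$. The last of these is nonzero, since its derivative generates $\Omega^3_D \otimes_D k \cong k$. Any three matrices with entries in the maximal ideal of $D$ commute and have square zero.

\begin{lem}
\label{lem:commuting}
If $\rho_1, \rho_2, \rho_3 \in M_n(k)$ commute and satisfy $\rho_i^3 = \rho_i$, then
\[
	\tau(x_1\rho_1, x_2\rho_2, x_3\rho_3) = \tr(\rho_1\rho_2\rho_3)\, x_1\, dx_2\, dx_3.
\]
\end{lem}

\begin{proof}
Let $\tilde D$ be the localization of $k[x_1, x_2, x_3]$ at the origin, and let
\[
	\tilde C = \bigl(\tilde D[X_1, X_2, X_3]/(X_i^3 - x_i^2 X_i : 1 \leq i \leq 3)\bigr) \ltimes \tilde D^n,
\]
where $X_i$ acts by $x_i\rho_i$. This is a local ring, free over $\tilde D$, whose base change to $D$ is $E_D(x_1\rho_1, x_2\rho_2, x_3\rho_3)$. So it suffices to prove the formula for the trace of $X_1\, dX_2\, dX_3$ from $\tilde C$ to $\tilde D$.

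Differentiating the relations gives $(3X_i^2 - x_i^2)\, dX_i = 2x_i X_i\, dx_i$. Multiplying by $(3X_i^2 - 2x_i^2)/2$ and using $X_i^3 = x_i^2 X_i$, we get $x_i^4\, dX_i = x_i^3 X_i\, dx_i$. By linearity,
\[
	x_2^4 x_3^4\, \tau_{\tilde C/\tilde D}(X_1\, dX_2\, dX_3) = x_2^3 x_3^3 \Tr_{\tilde C/\tilde D}(X_1X_2X_3)\, dx_2\, dx_3.
\]
The trace of $X_1X_2X_3$ on the first summand of $\tilde C$ is zero, since $X_i$ has trace zero on $\tilde D[X_i]/(X_i^3 - x_i^2X_i)$. On the second summand it is $x_1x_2x_3 \tr(\rho_1\rho_2\rho_3)$. As $\Omega^2_{\tilde D}$ is free, we may cancel $x_2^4x_3^4$.
\end{proof}

Now consider the pairwise anticommuting matrices
\[
	J_2 = \begin{pmatrix} 0 & 1 \\ 1 & 0 \end{pmatrix}, \qquad J_3 = \begin{pmatrix} 1 & 0 \\ 0 & -1 \end{pmatrix}, \qquad J_1 = J_2J_3.
\]
They satisfy $J_2^2 = J_3^2 = 1$ and $J_1^2 = J_1J_2J_3 = -1$.

\begin{lem}
\label{lem:anticommuting}
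We have $\tau(x_1J_1, x_2J_2, x_3J_3) = 0$.
\end{lem}

\begin{proof}
Call this form $\xi$. For each $i$, the extension $D \to E_D(x_1J_1, x_2J_2, x_3J_3)$ has an automorphism which negates $x_i$ and $X_i$ and fixes the other variables and the basis of $D^2$. It negates $\omega$, hence also $\xi$. Each $dx_i\, dx_j$ is an eigenvector for all three sign changes and is fixed by one of them, so $\xi$ is a scalar multiple of $x_1\, dx_2\, dx_3$.

The matrix $g = J_2 + J_3$ is invertible, since $g^2 = 2$, and
\[
	gJ_1 = -J_1g, \qquad gJ_2 = J_3g, \qquad gJ_3 = J_2g.
\]
So there is another automorphism of the extension, given by
\[
	(x_1, x_2, x_3) \mapsto (-x_1, x_3, x_2), \qquad (X_1, X_2, X_3) \mapsto (X_1, X_3, X_2),
\]
and by $g$ on $k^2 \subset D^2$. It negates $\omega$, hence also $\xi$, but it fixes $x_1\, dx_2\, dx_3$. Therefore $\xi = 0$.
\end{proof}

\subsection{The tower}

The matrices $J_i \otimes J_i$ commute, because the two signs cancel. (The same cancellation underlies the Mermin--Peres square in quantum mechanics \cite{Mermin}.) We build a tower in which each step contributes one tensor factor.

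\begin{proof}[Proof of Theorem~\ref{thm:transitivity}]
Let $A = k[s_1, s_2, s_3]/(s_1, s_2, s_3)^2$ be a second copy of $D$. Let $M = A^2$, regarded as a $(D \otimes A)$-module on which $x_i$ acts by $s_iJ_i$. Define local rings
\[
	B = (D \otimes A) \ltimes M, \qquad C = E_B(x_1J_1, x_2J_2, x_3J_3).
\]
Then $A \to B \to C$ are free extensions. The second is the base change along $D \to B$ of the extension in Lemma~\ref{lem:anticommuting}, so
\begin{equation}
\label{eq:zero}
	\tau_{C/B}(\omega) = 0.
\end{equation}

To compute $\tau_{C/A}(\omega)$, we apply Lemma~\ref{lem:rees} with $C_0 = E \otimes A$. As a $C_0$-module,
\[
	C/C_0 = \bigl(E \otimes (B/A)\bigr) \oplus (k^2 \otimes B),
\]
where $X_i$ acts on the second summand by $J_i \otimes x_i$. Filter the first summand using the powers of the maximal ideal of $E$. Filter the second using the ideals
\[
	M \subset (x_1A + x_2A + x_3A) \oplus M \subset B.
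\]
All the subquotients are free over $A$. On the subquotient $k^2 \otimes M \cong A^4$, the element $X_i$ acts by $s_i (J_i \otimes J_i)$, and on every other subquotient it acts by zero. Hence
\[
	\tau_{C/A}(\omega) = \tau(s_1\rho_1, s_2\rho_2, s_3\rho_3), \qquad \text{where} \qquad \rho_i = (J_i \otimes J_i) \oplus 0.
\]
The $J_i \otimes J_i$ are commuting involutions whose product is the $4 \times 4$ identity matrix. By Lemma~\ref{lem:commuting},
\[
	\tau_{C/A}(\omega) = 4\, s_1\, ds_2\, ds_3 \neq 0.
\]
Together with (\ref{eq:zero}), this shows that $\tau_{C/A} \neq \tau_{B/A} \circ \tau_{C/B}$.
\end{proof}

This proves Theorem~\ref{thm:main}(2). For $q \leq 1$, Proposition~\ref{prop:AL} gives a transitive system. For $q \geq 2$, a transitive system over $k$ restricts to one over any quotient field $k/\mathfrak{m}$. This contradicts Corollary~\ref{cor:no_trace} if that field has characteristic $2$, and Theorem~\ref{thm:transitivity} otherwise.

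\begin{rmk}
Over a field of characteristic other than $2$, the map $\theta$ is injective on $2$-forms. If the square (\ref{eq:square}) could always be completed for $q = 2$, then the left map would be $T_2/2$, and it would inherit transitivity from $\chi$. So the bicategorical trace on Hochschild homology does not restrict to differential forms, even in characteristic zero.
\end{rmk}

\section{Milnor $K$-theory}
\label{sec:milnor}

We now transport the two obstructions to Milnor $K$-theory. For a local ring $R$ with infinite residue field, $K^M_*(R)$ is the tensor algebra on $R^\times$ modulo the Steinberg relations. We use the following facts about such rings.
\begin{itemize}
\item The map $K^M_2(R) \to K_2(R)$ is an isomorphism \cite{vdK}. In particular, symbols are skew-symmetric and $\{u, u\} = \{-1, u\}$.
\item The kernel of $K^M_n(R) \to K_n(R)$ is annihilated by $(n-1)!$ \cite{NS}.
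\item Whenever $1 - ab$ is a unit, there is a Dennis--Stein symbol $\langle a, b \rangle \in K_2(R)$ \cite[III.5.11]{Weibel}. These symbols satisfy
\begin{gather*}
	\langle a, b \rangle = -\langle b, a \rangle, \qquad \langle a, b \rangle + \langle a, c \rangle = \langle a, b + c - abc \rangle, \\
	\langle a, bc \rangle = \langle ab, c \rangle + \langle ac, b \rangle,
\end{gather*}
and $\langle a, u \rangle = \{1 - au, u\}$ if $u$ is a unit.
\end{itemize}

\subsection{Symbols killed by a flat cover}

The following is a variant of Bloch's description of the tangent space to $K$-theory \cite{Bloch} (see also \cite{GO}). We use two infinitesimal parameters so that it holds at the prime $2$.

\begin{lem}
\label{lem:bloch}
Let $R$ be a local ring with infinite residue field. Put $R' = R[\epsilon_1, \epsilon_2]/(\epsilon_1^2, \epsilon_2^2)$ and $\epsilon = \epsilon_1\epsilon_2$. For $q \geq 1$ there is a natural injective homomorphism
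\[
	\iota_q : \Omega^q_{R/\Z} \to K^M_{q+1}(R'), \qquad a \dlog u_1 \cdots \dlog u_q \mapsto \{1 + a\epsilon, u_1, \ldots, u_q\}.
\]
\end{lem}

\begin{proof}
Consider the symbols $\langle x, b \rangle$ for $x \in \epsilon R$ and $b \in R$. Since $\epsilon^2 = 0$, the first two relations show that they are additive in $x$. For $a \in R$, the third relation gives
\[
	\langle x, \epsilon a \rangle = \langle x\epsilon_1, \epsilon_2 a \rangle + \langle x\epsilon_2 a, \epsilon_1 \rangle = 0,
\]
because $x\epsilon_1 = x\epsilon_2 = 0$. Hence
\[
	\langle x, b \rangle + \langle x, c \rangle = \langle x, b + c - xbc \rangle = \langle x, b + c \rangle + \langle x, -xbc \rangle = \langle x, b + c \rangle.
\]
The third relation is also the Leibniz rule in $b$. So $a\, db \mapsto \langle -a\epsilon, b \rangle$ defines $\iota_1$, and $\iota_1(a \dlog u) = \{1 + a\epsilon, u\}$.

In particular $\{1 + a\epsilon, -1\} = 0$. It follows that $\{1 + a\epsilon, u_1, \ldots, u_q\}$ vanishes when two of the $u_i$ coincide, so this symbol defines a homomorphism on $\bigwedge^q_R (R \otimes_\Z R^\times)$. The $R$-linear map $R \otimes_\Z R^\times \to \Omega^1_{R/\Z}$ sending $a \otimes u$ to $a \dlog u$ is surjective because $R$ is local; let $N$ be its kernel. The kernel of its $q$th exterior power is additively generated by the elements $\nu \wedge u_2 \wedge \cdots \wedge u_q$ with $\nu \in N$. These map to $\iota_1(0) \cdot \{u_2, \ldots, u_q\} = 0$, so $\iota_q$ is well defined.

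Finally, $\epsilon\, d\epsilon = 0$, so $\dlog(1 + a\epsilon) = d(a\epsilon)$. Therefore
\[
	\dlog \iota_q(\alpha) = d(\epsilon\alpha) = (\epsilon_2\, d\epsilon_1 + \epsilon_1\, d\epsilon_2)\, \alpha + \epsilon\, d\alpha.
\]
The algebra $\Omega_{R'/\Z}$ is the tensor product of $\Omega_{R/\Z}$ with the forms of $\Z[\epsilon_1, \epsilon_2]/(\epsilon_1^2, \epsilon_2^2)$. Among the latter, the $1$-forms of bidegree $(1,1)$ are free on $\epsilon_2\, d\epsilon_1$ and $\epsilon_1\, d\epsilon_2$. The coefficient of $\epsilon_2\, d\epsilon_1$ recovers $\alpha$, so $\iota_q$ is injective.
\end{proof}

\begin{thm}
\label{thm:milnor_kernel}
Let $p$ be a prime and $n > p$. There is a free extension $R' \to S'$ of Artinian local rings with residue field $\Fbar_p$, of rank prime to $p$, and an element $\xi \in K^M_n(R')$ which maps to zero in both $K^M_n(S')$ and $K_n(R')$. We can arrange either that the order of $\xi$ is the largest power of $p$ dividing $(n-1)!$, or that $R'$ is an $\Fbar_p$-algebra and $\xi$ has order $p$.
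\end{thm}

\begin{proof}
Let $k$ be the strict henselization of $\Z_{(p)}$ in the first case and $\Fbar_p$ in the second. In both cases $\Omega^1_{k/\Z} = 0$, so forms relative to $k$ are absolute forms. Apply Theorem~\ref{thm:kernel} with $q = n - 1$ to obtain $R \to S$ and $\alpha$, and let $R' \to S'$ be obtained by adjoining $\epsilon_1$ and $\epsilon_2$. By Lemma~\ref{lem:bloch}, $\xi = \iota_q(\alpha)$ has the stated order and maps to zero in $K^M_n(S')$.

The composite of the pullback $K_n(R') \to K_n(S')$ and the transfer is multiplication by the rank $\ell^q$. So the image of $\xi$ in $K_n(R')$ is killed by $\ell^q$. It is also killed by a power of $p$, so it is zero.
\end{proof}

The second case is Theorem~\ref{thm:milnor_intro}(1). Letting $p$ range over the primes less than $n$ in the first case shows that any integer annihilating all the kernels of $K^M_n \to K_n$ is divisible by $(n-1)!$. With the theorem of Nesterenko and Suslin, this proves Theorem~\ref{thm:milnor_intro}(3).

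\subsection{Transitivity of norms}

The following is the precise form of Theorem~\ref{thm:milnor_intro}(2).

\begin{thm}
\label{thm:milnor_transitivity}
Let $k$ be an infinite field of characteristic other than $2$. There is no family of homomorphisms
\[
	N_{B/A} : K^M_j(B) \to K^M_j(A), \qquad 1 \leq j \leq 3,
\]
indexed by the free extensions $A \to B$ of local $k$-algebras, which is the usual norm for $j = 1$, satisfies $N_{B/A}(\xi \cdot \{u\}) = N_{B/A}(\xi) \cdot \{u\}$ for $u \in A^\times$, and is transitive and compatible with base change among local rings. If $k$ has characteristic zero, the same is true for $K^M_j \otimes \Q$.
\end{thm}

\begin{proof}
For a local $k$-algebra $R$, let $R[\delta] = R \otimes_k k[\delta]/(\delta^2)$. Gorchinskiy and Osipov \cite{GO} prove that if $R$ contains $1/2$ and is weakly $5$-fold stable, as any local ring with infinite residue field is, then
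\[
	a \dlog u_1 \cdots \dlog u_j \longmapsto \{1 + a\delta, u_1, \ldots, u_j\}
\]
defines an isomorphism from $\Omega^j_{R/\Z}$ to the kernel of $K^M_{j+1}(R[\delta]) \to K^M_{j+1}(R)$. Under it, multiplication by $a \in R$ corresponds to the substitution $\delta \mapsto a\delta$.

Suppose the norms exist. By base change along $\delta \mapsto 0$, the map $N_{B[\delta]/A[\delta]}$ preserves these kernels. It therefore induces maps
\[
	\tau_{B/A} : \Omega^j_{B/\Z} \to \Omega^j_{A/\Z}, \qquad 0 \leq j \leq 2,
\]
which are transitive and compatible with base change. In degree zero, $\tau_{B/A}$ is the trace, because the norm of $1 + b\delta$ is $1 + \Tr_{B/A}(b)\,\delta$. Base change along $\delta \mapsto a\delta$ shows that $\tau_{B/A}$ is $A$-linear, and the projection formula shows that it commutes with multiplication by $\dlog u$ for $u \in A^\times$. So it is $\Omega_{A/\Z}$-linear. In particular it preserves the ideal generated by the differentials of elements of $k$, and it descends to forms relative to $k$. This contradicts Theorem~\ref{thm:transitivity}.

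In characteristic zero the kernels above are $\Q$-vector spaces, so the argument applies unchanged after tensoring with $\Q$.
\end{proof}

Elmanto and Morrow \cite{EM} construct motivic cohomology for all quasi-compact quasi-separated schemes over a field. For a local ring $R$ containing a field, they show that multiplication of units induces isomorphisms from the improved Milnor $K$-groups to $H^n_{\mathrm{mot}}(R, \Z(n))$ for $n \geq 1$. When the residue field is infinite, the improved groups are the groups $K^M_n(R)$ \cite{Kerz10}. Theorems~\ref{thm:milnor_kernel} and \ref{thm:milnor_transitivity} therefore give the following.

\begin{cor}
\label{cor:motivic}
The groups $H^n_{\mathrm{mot}}(-, \Z(n))$ do not have finite flat transfers, in the following senses.
\begin{enumerate}
\item For $n > p$, there is a finite locally free morphism $h$ of Artinian $\Fbar_p$-schemes for which no homomorphism $h_*$ on these groups satisfies $h_*h^* = \deg h$.
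\item Over a field of characteristic zero, there are no pushforwards for $n \leq 3$ along all finite locally free morphisms which extend the norm on units and satisfy the projection formula, base change, and transitivity. This remains true with rational coefficients.
\end{enumerate}
\end{cor}

\end{document}
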